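\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{alg}[thm]{Algorithm}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\xb}{\bar{x}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Polynomial ascent fields and linear convergence\\ for semi-algebraic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a single deterministic first-order black-box method minimizes every locally Lipschitz semi-algebraic function at a linear rate, provided the infimum is attained. No convexity, growth condition or active manifold is required, and minimizers need not be isolated. The reason is structural: near any point, and above its level, such a function increases along polynomial vector fields of fixed degree. As a consequence, we characterize quadratic growth in subdifferential terms. For functions on $\R^n$ definable in an arbitrary o-minimal structure, we prove that nested bisection locally reaches accuracy $\varepsilon$ in $O(\log^n(1/\varepsilon))$ subgradient evaluations.
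\end{abstract}

\section{Introduction}

Fast local convergence in nonsmooth optimization is usually derived from a growth condition. The standard one asks that a minimizer $\xb$ of a function $f$ satisfy, for some $\alpha>0$,
\begin{equation}\label{eq:qg}
f(x)\ge f(\xb)+\frac{\alpha}{2}\|x-\xb\|^2\qquad\text{for all $x$ near $\xb$.}
\end{equation}
For semi-algebraic $f$, under a mild continuity assumption, Drusvyatskiy and Ioffe \cite{DI} proved that \eqref{eq:qg} is equivalent to the error bound $\|x-\xb\|\le\kappa\, d(0;\partial f(x))$. They conjectured an analogous equivalence at non-isolated minimizers, which Ph\d{a}m \cite{Pham} later refuted.

Error bounds matter because they make proximal methods converge linearly \cite{DL}. A proximal step, however, is itself a nonsmooth optimization problem. Can one converge linearly when $f$ is a black box that returns only a value and one subgradient?

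For convex functions, cutting-plane methods do so at a rate depending on the dimension \cite{NY}. Accuracy $\varepsilon$ also costs only a power of $\log(1/\varepsilon)$ for star-convex functions \cite{LV}. For general Lipschitz functions, the known bounds for approximate stationarity are polynomial in $1/\varepsilon$ \cite{DDLPY}; for the subgradient method on semi-algebraic functions, see \cite{CS}. The result closest to ours is due to Davis and Jiang \cite{DJ}. Their method converges nearly linearly when \eqref{eq:qg} holds and $f$ has a suitably regular smooth active manifold, as is the case for generic linear perturbations of a semi-algebraic function. Other fast methods assume sharp growth \cite{CD}, linear growth of the Goldstein modulus \cite{KL}, or piecewise smoothness \cite{GU,LZ}. To our knowledge, no rate close to linear was known for all semi-algebraic functions, even under \eqref{eq:qg}.

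In this paper we answer the question affirmatively, and find that none of these assumptions is needed. Cutting-plane methods rest on the convex inequality
\[
\ip{v}{x-\xb}\ge f(x)-f(\xb)\qquad\text{for }v\in\partial f(x).
\]
For semi-algebraic functions the left-hand side can be negative arbitrarily close to a minimizer satisfying \eqref{eq:qg} (Example~\ref{ex:cusp}). Our main result, Theorem~\ref{thm:main}, restores the inequality by replacing $x-\xb$ with a polynomial vector field. For any locally Lipschitz semi-algebraic $f$ and any point $\xb$, there are a polynomial mapping $V$ and an integer $a$ such that
\begin{equation}\label{eq:intro}
\ip{v}{V(x,t)}\ge t^{a}\qquad\text{whenever $x$ is near $\xb$, }\ v\in\partial f(x),\ \ 0<t\le f(x)-f(\xb).
\end{equation}
Weierstrass approximation easily gives an ascent field for each fixed $t$. The content of \eqref{eq:intro} is that the degree stays bounded as $t\searrow0$.

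Inequality \eqref{eq:intro} is linear in the unknown field. We may therefore run the ellipsoid method in a space of polynomial vector fields, querying $f$ at a zero of the current field. This gives linear convergence (Theorem~\ref{thm:linear} and Corollary~\ref{cor:universal}). Searching over mappings and playing their fixed points is a known device from equilibrium computation \cite{GGM}, where it has also been combined with the ellipsoid method and with polynomial mappings \cite{ZhangEVI,ZhangPhi}. What is new here is \eqref{eq:intro}, which makes that device solve every semi-algebraic problem.

The scope of the result should be stated clearly. We count oracle calls. Each iteration also solves a polynomial variational inequality that does not involve $f$, and we do not bound its arithmetic cost. The degree, the exponent and the neighborhood in \eqref{eq:intro} depend on $f$ and are not estimated. Unlike the rate in \cite{DJ}, ours depends on the dimension.

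Section~\ref{sec:prelim} collects the tools we use. Section~\ref{sec:main} proves \eqref{eq:intro}, and Section~\ref{sec:linear} derives linear convergence. In Section~\ref{sec:opt} we return to a question of \cite{DI} and characterize \eqref{eq:qg} through the subdifferential alone. Section~\ref{sec:omin} treats arbitrary o-minimal structures by a different and elementary argument.

\section{Preliminaries}\label{sec:prelim}

\subsection{Subgradients and oracles}

We write $\|\cdot\|$ for the Euclidean norm, $\B_r(x)$ for the closed ball, and $e_1,\dots,e_n$ for the standard basis of $\R^n$. A \emph{box} is a product of $n$ compact intervals of positive length.

For a locally Lipschitz function $f\colon\R^n\to\R$, the symbol $\partial f$ denotes the Clarke subdifferential \cite{Clarke}. It has nonempty compact convex values and a closed graph, and it is locally bounded. Since it contains the limiting subdifferential, our results apply to limiting subgradients as well. Along any $C^1$ curve $x(\cdot)$ we have
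\begin{equation}\label{eq:clarke}
(f\circ x)'(\tau)\le\max_{v\in\partial f(x(\tau))}\ip{v}{\dot x(\tau)}\qquad\text{for almost every }\tau .
\end{equation}

\begin{defn}[First-order oracle]
An \emph{oracle call} at a point $x$ returns $f(x)$ and one vector $v\in\partial f(x)$. The choice of $v$ is arbitrary and may be adversarial.
\end{defn}

\subsection{Semi-algebraic and algebraic geometry}

We follow \cite{BCR} for semi-algebraic geometry and \cite{DM} for o-minimal structures on the real field. \emph{Definable} means definable in a fixed such structure, the semi-algebraic sets being the basic example. If $f$ is definable, then so is the graph of $\partial f$.

\begin{thm}[{\L}ojasiewicz inequality {\cite[Corollary 2.6.7]{BCR}}]\label{thm:loj}
Let $\varphi$ and $\psi$ be continuous semi-algebraic functions on a compact semi-algebraic set, with $\varphi^{-1}(0)\subset\psi^{-1}(0)$. Then $|\psi|^{\nu}\le C|\varphi|$ for some integer $\nu\ge1$ and some $C>0$.
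\end{thm}

\begin{thm}[Projection formula \cite{BDLS}]\label{thm:proj}
Consider a locally Lipschitz definable function $f\colon\R^n\to\R$ and a definable set $A\subset\R^n$. There is a partition of $\R^n$ into finitely many definable $C^1$ manifolds $S$, each contained in $A$ or disjoint from it, such that $f|_S$ is $C^1$ and
\[
\ip{v}{w}=d(f|_S)(x)\,w\qquad\text{for all }x\in S,\ w\in T_xS,\ v\in\partial f(x).
\]
\end{thm}

Let $X\subset\R^n$ be an irreducible real algebraic set, with ring of polynomial functions $\R[X]$ and field of rational functions $\R(X)$. A property holds at \emph{generic} points of $X$ if it holds outside a proper algebraic subset. A \emph{rational field} on $X$ is an $\R$-linear derivation $\xi$ of $\R(X)$. We identify it with the tuple $(\xi x_1,\dots,\xi x_n)$, which at generic points is defined and tangent to $X$.

\begin{thm}[Resolution of singularities \cite{Hironaka,Kollar}]\label{thm:res}
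Let $X$ be an irreducible real algebraic set of dimension $d\ge1$, and let $0\ne\delta\in\R[X]$. There are a smooth integral variety over $\R$ and a projective birational morphism $\pi$ from it to $\operatorname{Spec}\R[X]$ with the following property. At each real point there is a regular system of parameters $y_1,\dots,y_d\in\R(X)$ in which $\delta\circ\pi$ is a unit times a monomial.
\end{thm}

Write $M$ for the set of real points of this variety. We use the following standard consequences.
\begin{itemize}
\item $M$ is a real-analytic manifold and the $y_i$ are local coordinates on it. A nonzero element of $\R[X]$ pulls back to a function with nowhere dense zero set.
\item The mapping $\pi\colon M\to X$ is proper. A generic point of $X$ has a unique preimage, near which $\pi$ is a diffeomorphism.
\item $M$ is a closed subset of the product of $X$ with a real projective space. Embedding the latter by the functions $z_iz_j/\|z\|^2$, we may regard $M$ as a closed subset of a Euclidean space whose coordinates $\zeta$ restrict to elements of $\R(X)$.
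\end{itemize}

\begin{thm}[Abhyankar--Jung; see \cite{PR}]\label{thm:AJ}
Consider a monic polynomial with coefficients in the ring $\C\{y_1,\dots,y_d\}$ of convergent power series. If its discriminant is a unit times a monomial, then all its roots lie in $\C\{y_1^{1/q},\dots,y_d^{1/q}\}$ for some integer $q\ge1$.
\end{thm}

\section{Polynomial ascent fields}\label{sec:main}

Throughout this section, $\cH$ is a finite family of locally Lipschitz semi-algebraic functions on $\R^n$, all vanishing at the origin. We first construct an ascent field at the generic points of one algebraic set.

The idea is as follows. After resolution, each $h\in\cH$ is locally a fractional monomial times a unit, so it increases along the Euler field $\sum y_i\,\partial/\partial y_i$. The condition that $\xi h/h$ be positive is convex in $\xi$. After a normalization it is also stable under uniformly small errors, and the local fields can then be patched with polynomial weights.

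\begin{lem}[Ascent along an algebraic set]\label{lem:generic}
Let $X\subset\R^n$ be an irreducible real algebraic set of dimension $d\ge1$. There exist an algebraic set $Y\subsetneq X$, a neighborhood $U$ of the origin, and a polynomial mapping $W\colon\R^n\to\R^n$ vanishing on $Y$, such that
\[
\ip{v}{W(x)}>0\qquad\text{whenever }x\in(X\setminus Y)\cap U,\ \ h\in\cH,\ \ h(x)>0,\ \ v\in\partial h(x).
\]
\end{lem}

\begin{proof}
Apply Theorem~\ref{thm:proj} with $A=X$ to each $h\in\cH$. Discard the singular points of $X$ and the Zariski closures of the strata in $X$ of dimension less than $d$. Near each remaining point $x$, the set $X$ is a $d$-dimensional manifold on which every $h\in\cH$ is $C^1$. For any rational field $\xi$ defined at $x$ we then have
\[
\ip{v}{\xi(x)}=\xi h(x)\qquad\text{for all }v\in\partial h(x),
\]
where $\xi h$ is the derivative of $h|_X$ along $\xi$.

It therefore suffices to find a rational field $\xi$ and a neighborhood $U$ of the origin such that
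\begin{equation}\label{eq:goal}
\xi h(x)>0\qquad\text{for generic }x\in X\cap U\text{ and all }h\in\cH\text{ with }h(x)>0 .
\end{equation}
Indeed, choose a polynomial $w$, not identically zero on $X$, that vanishes on all the exceptional sets and is a common denominator of the components of $\xi$. Then take $Y=X\cap w^{-1}(0)$ and $W=w\cdot(w\xi)$.

\medskip\noindent\emph{Step 1: an algebraic equation.}
The union of the graphs of the functions $h|_X$ is semi-algebraic of dimension $d$, and so is its Zariski closure. As $X\times\R$ has dimension $d+1$, some nonzero element of $\R[X][T]$ vanishes on this union. Multiply it by $T-1$. Then, working in $\R(X)[T]$, remove repeated factors and the factor $T$, and make the result monic. We obtain
\[
P(T)=T^m+c_1T^{m-1}+\dots+c_m\in\R(X)[T],\qquad m\ge1 .
\]
For generic $x$, the polynomial $P(x,\cdot)$ has $m$ distinct nonzero complex roots, and each value $h(x)$ is either zero or one of these roots.

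Let $b\in\R[X]$ be a common denominator of the $c_j$. The monic polynomial $\widetilde P(T)=b^mP(T/b)$ has coefficients in $\R[X]$. Let $\delta\neq 0$ be the product of $b$, the constant term of $\widetilde P$, and the discriminant of $\widetilde P$. Take $\pi\colon M\to X$ from Theorem~\ref{thm:res} for this $\delta$, and identify generic points of $X$ with their preimages in $M$. The set $E=\pi^{-1}(0)$ is compact. If it is empty, then by properness no generic point is near the origin and \eqref{eq:goal} is vacuous. So assume $E\ne\emptyset$.

\medskip\noindent\emph{Step 2: local fields.}
Fix $p\in E$ and parameters $y_1,\dots,y_d$ at $p$ as in Theorem~\ref{thm:res}. Consider the rational field
\[
\eta_p=\sum_{i=1}^d y_i\frac{\partial}{\partial y_i}.
\]
Each of the three factors of $\delta$ is a unit times a monomial in $y$. Fix signs $\sigma_i\in\{\pm1\}$ and a small orthant $O=\{0<\sigma_iy_i<\varrho\text{ for all }i\}$. By Theorem~\ref{thm:AJ}, after a substitution $y_i=\sigma_iz_i^q$ all roots of $\widetilde P$ lie in $\C\{z\}$. We may use the same $q$ for all $2^d$ orthants.

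The product of these roots is a unit times a monomial, and hence so is each root. Dividing by $b$, we find that the roots of $P$ on $O$ are
\[
\tau_l=z^{\beta_l}\,u_l(z),\qquad \beta_l\in\mathbf{Z}^d,\quad u_l\in\C\{z\},\quad u_l(0)\ne0\qquad(l=1,\dots,m).
\]
Since $\eta_p=\frac1q\sum_i z_i\,\partial/\partial z_i$, we obtain
\begin{equation}\label{eq:euler}
\frac{\eta_p\tau_l}{\tau_l}\ \longrightarrow\ \frac1q\sum_{i=1}^d(\beta_l)_i\qquad\text{as }z\to0 .
\end{equation}

For small $\varrho$, the function $\delta\circ\pi$ has no zeros on $O$. Thus $0,\tau_1,\dots,\tau_m$ are continuous and pairwise distinct at every point of $O$. For $h\in\cH$, the continuous function $h\circ\pi$ takes one of these values on a dense subset of $O$, hence at every point. Since $O$ is connected, either $h\circ\pi\equiv0$ on $O$, or $h\circ\pi\equiv\tau_l$ on $O$ for a single index $l$.

In the second case, $\tau_l\to h(0)=0$ as $z\to0$ in any manner within the open orthant. This forces $\beta_l\ge0$ and $\beta_l\ne0$, so the limit in \eqref{eq:euler} is at least $1/q$. Consequently $p$ has an open neighborhood $N_p\subset M$ with two properties at its generic points:
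\begin{itemize}
\item[(i)] the quotients $\eta_p\tau_l/\tau_l$, for $l=1,\dots,m$, are uniformly bounded;
\item[(ii)] $\eta_ph/h\ge\frac1{2q}$ for every $h\in\cH$ that is positive at the point.
\end{itemize}

\medskip\noindent\emph{Step 3: normalization.}
At a generic point of $X$, each complex root $\tau$ of $P$ extends to a local analytic branch. Its logarithmic derivative along $\eta_p$ is
\[
-\frac{(\eta_pP)(\tau)}{\tau P'(\tau)},
\]
where $\eta_p$ acts on the coefficients of $P$. The elementary symmetric functions $s_1,\dots,s_m$ of these $m$ numbers are symmetric in the roots of $P$, so they belong to $\R(X)$. Set
\[
G_p=2+s_1^2+\dots+s_m^2\in\R(X),\qquad \xi_p=\eta_p/G_p .
\]
By Cauchy's bound for the roots of a polynomial, each of the $m$ logarithmic derivatives has modulus at most $1+\max_j|s_j|\le G_p$. Near a generic point where $h>0$, the function $h|_X$ is one of the branches. Moreover, $G_p$ is bounded at the generic points of $N_p$, by (i). Hence there is $\gamma_p>0$ such that, for $h\in\cH$ and generic $x$ with $h(x)>0$,
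\begin{equation}\label{eq:norm}
\Big|\frac{\xi_ph(x)}{h(x)}\Big|\le1\ \text{ always},\qquad\text{and}\qquad \frac{\xi_ph(x)}{h(x)}\ge\gamma_p\ \text{ if }x\in N_p .
\end{equation}

\medskip\noindent\emph{Step 4: patching.}
Cover $E$ by finitely many sets $N_{p_1},\dots,N_{p_J}$, and put $\gamma=\min_j\gamma_{p_j}$. Let $K\subset\bigcup_jN_{p_j}$ be a compact neighborhood of $E$ in $M$. Choose a continuous partition of unity $\lambda_1,\dots,\lambda_J$ on $K$ subordinate to this cover.

By the Weierstrass theorem, there are polynomials $\mu_j$ in the coordinates $\zeta$ with $|\mu_j-\lambda_j|\le\gamma/(2J)$ on $K$. These belong to $\R(X)$, so $\xi=\sum_j\mu_j\xi_{p_j}$ is a rational field. At a generic point of $K$ where $h>0$, the bounds \eqref{eq:norm} give
\[
\frac{\xi h}{h}=\sum_j\lambda_j\frac{\xi_{p_j}h}{h}+\sum_j(\mu_j-\lambda_j)\frac{\xi_{p_j}h}{h}\ \ge\ \gamma-\frac{\gamma}{2}>0 .
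\]
Since $\pi$ is proper, $\pi^{-1}(X\cap U)\subset K$ for some neighborhood $U$ of the origin. Only finitely many exceptional sets have been used, so \eqref{eq:goal} follows.
\end{proof}

We now reach the main result. The field in Lemma~\ref{lem:generic} vanishes on a smaller algebraic set, to which the lemma applies again. The proof adds up the resulting fields with rapidly decreasing weights.

\begin{thm}[Polynomial ascent fields]\label{thm:main}
Consider a point $\xb\in\R^n$ and a finite family $\cH$ of locally Lipschitz semi-algebraic functions on $\R^n$ vanishing at $\xb$. There exist $r>0$, an integer $a\ge1$, and a polynomial mapping $V\colon\R^n\times\R\to\R^n$ such that
\[
\ip{v}{V(x,t)}\ge t^a\qquad\text{whenever }x\in\B_r(\xb),\ \ h\in\cH,\ \ 0<t\le h(x),\ \ v\in\partial h(x).
\]
\end{thm}

\begin{proof}
We may assume $\xb=0$. We build algebraic sets $\R^n=X_0\supsetneq X_1\supsetneq\cdots$ and polynomial fields $W_0,W_1,\dots$ as follows.

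If $X_j$ is infinite, write $X_j=X\cup X'$, where $X$ is an irreducible component of positive dimension and $X'$ is the union of the other components. Take $Y$ and $W$ from Lemma~\ref{lem:generic}, and a nonnegative polynomial $g$ whose zero set is $X'$. Set
\[
X_{j+1}=Y\cup X',\qquad W_j=gW .
\]
Since $X$ is irreducible, $X_{j+1}\ne X_j$. A strictly decreasing chain of algebraic sets terminates, so some $X_J$ is finite. Choose $r>0$ such that $\B_r(0)$ meets $X_J$ at most in the origin and lies in all the neighborhoods supplied by the lemma.

Consider the compact semi-algebraic sets
\[
\Sigma_j=\bigcup_{h\in\cH}\big\{(x,t,v):\ x\in X_j\cap\B_r(0),\ \ 0\le t\le h(x),\ \ v\in\partial h(x)\big\}.
\]
By construction, the function $\varphi_j=t\ip{v}{W_j(x)}$ is nonnegative on $\Sigma_j$. At a point with $t>0$, it vanishes exactly when $x\in X_{j+1}$.

We claim that for each $j$ there is a polynomial mapping $V_j(x,t)$ with $\ip{v}{V_j(x,t)}>0$ on $\Sigma_j\cap\{t>0\}$. For $j=J$ this set is empty, and we take $V_J=0$.

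Suppose that $V_{j+1}$ is given. Put $\psi=\ip{v}{V_{j+1}(x,t)}$ and $A=\Sigma_j\cap\{\psi\le0\}$. On the compact set $A$, the equality $\varphi_j=0$ implies $t=0$, for otherwise $x\in X_{j+1}$ and $\psi>0$. By Theorem~\ref{thm:loj} and the boundedness of $\psi$, there are an integer $\nu\ge1$ and a constant $C>0$ with $t^\nu|\psi|\le C\varphi_j$ on $A$. Define
\[
V_j=2C\,t\,W_j+t^\nu V_{j+1},\qquad\text{so that}\qquad\ip{v}{V_j(x,t)}=2C\varphi_j+t^\nu\psi .
\]
Let $t>0$. On $A$ the last expression is at least $C\varphi_j>0$, and on $\Sigma_j\setminus A$ it is at least $t^\nu\psi>0$. This proves the claim.

Finally, the function $\max\{\ip{v}{V_0(x,t)},0\}$ can vanish on $\Sigma_0$ only where $t=0$. By Theorem~\ref{thm:loj}, it dominates a positive multiple of some power $t^a$. A multiple of $V_0$ is the required mapping.
\end{proof}

The next two examples show that the field $x-\xb$ does not suffice, and that the theorem fails for general Lipschitz functions.

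\begin{exa}[Ordinary cuts can remove the minimizer]\label{ex:cusp}
The function
\[
f(x)=\big|\,x_2-|x_1|^{3/2}\big|+x_1^2
\]
on $\R^2$ satisfies \eqref{eq:qg} at the origin. Its valley $x_2=|x_1|^{3/2}$ is not a $C^2$ curve, so $f$ has no smooth active manifold there. At $x=(s,s^{3/2})$ with $s>0$, the vector $v=(2s-\frac32s^{1/2},1)$ is a subgradient. For small $s$ we have $\ip{v}{x}=2s^2-\frac12s^{3/2}<0$. On the other hand, the linear field $V(x)=(2x_1,3x_2)$ satisfies
\[
\ip{v}{V(x)}=3\big|\,x_2-|x_1|^{3/2}\big|+4x_1^2\ge3f(x)\qquad\text{for all }x\text{ and all }v\in\partial f(x).
\]
\end{exa}

\begin{exa}[Failure without semi-algebraicity]
The function $f(x)=2x^2+\frac12x^2\sin(1/x)$, with $f(0)=0$, is taken from \cite{DI}. It is locally Lipschitz and satisfies \eqref{eq:qg} at the origin. It has critical points with positive values arbitrarily close to the origin, so no ascent field of any kind exists.
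\end{exa}

\section{Linear convergence with a first-order oracle}\label{sec:linear}

For $D\ge1$, let $\cV_D$ be the space of polynomial mappings $\R^n\to\R^n$ of degree at most $D$, with the Euclidean norm on coefficients. Its dimension is $N=n\binom{n+D}{n}$. The following method maintains an ellipsoid of candidate ascent fields.

\begin{alg}[Ellipsoid method on vector fields]\label{alg:main}
The input is a box $Q$ and a degree $D$. Let $\mathcal{E}_0$ be the unit ball of $\cV_D$. For $k=0,1,\dots$, let $U_k$ be the center of $\mathcal{E}_k$ and proceed as follows.
\begin{enumerate}
\item Find $x_k\in Q$ with $\ip{U_k(x_k)}{x-x_k}\ge0$ for all $x\in Q$. Call the oracle at $x_k$ to obtain $v_k\in\partial f(x_k)$.
\item If $U_k(x_k)=0$, set $w_k=v_k$. Otherwise pick $w_k\in\{\pm e_1,\dots,\pm e_n\}$ with $\ip{w_k}{U_k(x_k)}<0$.
\item If $w_k=0$, stop. Otherwise let $\mathcal{E}_{k+1}$ be the ellipsoid of least volume containing
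\[
\big\{U\in\mathcal{E}_k:\ \ip{w_k}{U(x_k)}\ge\ip{w_k}{U_k(x_k)}\big\}.
\]
\end{enumerate}
We write $\hat x_k$ for a point of least value among $x_0,\dots,x_k$. After a stop, the last point is repeated.
\end{alg}

The point $x_k$ exists by Brouwer's theorem, and finding it requires no information about $f$. In the second case of Step~2, the point $x_k$ lies on the face of $Q$ with outer normal $w_k$. In both cases $\ip{w_k}{U_k(x_k)}\le0$.

Since $\cV_D$ contains the constant fields, Step~3 is a genuine central cut. The standard estimate \cite{GLS} therefore gives
\begin{equation}\label{eq:vol}
\operatorname{vol}\mathcal{E}_k\le\exp\Big(-\frac{k}{2(N+1)}\Big)\operatorname{vol}\mathcal{E}_0 .
\end{equation}

\begin{thm}[Local linear convergence]\label{thm:linear}
Consider a locally Lipschitz semi-algebraic function $f\colon\R^n\to\R$ and a point $\xb\in\R^n$. There exist $r>0$ and integers $a,D_0\ge1$ with the following property. For every box $Q\subset\B_r(\xb)$ containing $\xb$ in its interior and every $D\ge D_0$, there is a constant $C$ such that Algorithm~\ref{alg:main} satisfies
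\[
f(\hat x_k)-f(\xb)\le C\exp\Big(-\frac{k}{2aN(N+1)}\Big)\qquad\text{for all }k\ge0,
\]
whatever choices are made by the oracle and in Steps 1 and 2.
\end{thm}

\begin{proof}
Apply Theorem~\ref{thm:main} to the family consisting of $f-f(\xb)$ and the $2n$ functions $\ip{\pm e_i}{\cdot-\xb}$. This gives $r$, $a$ and $V$. Let $D_0\ge1$ bound the degree of $V$ in $x$.

Fix $Q$ and $D$. Choose $R\ge1$ with $\|V(\cdot,t)\|\le R$ for all $t\in[0,1]$. Choose $\Lambda\ge1$ such that
\[
|\ip{w}{U(x)}|\le\Lambda\|U\|\qquad\text{for all }U\in\cV_D,\ \ x\in Q,\ \ w\in\partial f(x)\cup\{\pm e_1,\dots,\pm e_n\}.
\]
Fix $k$ and suppose that $\varepsilon=f(\hat x_k)-f(\xb)$ is positive. Set $t=\min\{\varepsilon,\,1,\,d(\xb;\operatorname{bd}Q)\}$. We claim that
\begin{equation}\label{eq:cut}
\ip{w_j}{V(x_j,t)}\ge t^a\qquad\text{for all }j\le k .
\end{equation}
In the first case of Step~2, this holds because $t\le f(x_j)-f(\xb)$. In the second case, $x_j$ lies on the face with outer normal $w_j$. Then $t\le\ip{w_j}{x_j-\xb}$, and $w_j$ is the gradient of the member $\ip{w_j}{\cdot-\xb}$ of our family. This proves \eqref{eq:cut}. In particular, the method has not stopped.

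Consider the ball in $\cV_D$ with center $V(\cdot,t)/(2R)$ and radius $\rho=t^a/(2R\Lambda)\le\frac12$. It lies in $\mathcal{E}_0$. By \eqref{eq:cut}, each of its elements $U$ satisfies
\[
\ip{w_j}{U(x_j)}\ge\frac{t^a}{2R}-\Lambda\rho=0\ge\ip{w_j}{U_j(x_j)}\qquad\text{for all }j\le k .
\]
So the ball survives every cut and lies in $\mathcal{E}_k$. Comparing volumes by \eqref{eq:vol} yields
\[
t\le(2R\Lambda)^{1/a}\exp\Big(-\frac{k}{2aN(N+1)}\Big).
\]
Since $f$ is bounded on $Q$, the ratio $\varepsilon/t$ is bounded by a constant depending only on $f$, $\xb$ and $Q$. The result follows.
\end{proof}

Suppose that $\xb$ is a local minimizer and that $f$ grows quadratically away from its set $S$ of nearby minimizers. Then, for small $r$, the distance $d(\hat x_k;S)$ also tends to zero linearly. This holds even when the error bound conjectured in \cite{DI} fails.

Neither the box nor the degree needs to be known in advance.

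\begin{cor}[A universal method]\label{cor:universal}
For each $n$ there is one deterministic method, with no input other than a first-order oracle, that has the following property. For every locally Lipschitz semi-algebraic function $f\colon\R^n\to\R$ attaining its infimum, there are $C>0$ and $\theta\in(0,1)$ such that the least value found in the first $k$ oracle calls is at most $\min f+C\theta^k$.
\end{cor}

\begin{proof}
Enumerate all pairs $(Q,D)$ in which $Q$ has rational vertices. Run Algorithm~\ref{alg:main} for all of them, with fixed selection rules, giving the $i$-th run those oracle calls whose index is an odd multiple of $2^{i-1}$. This run receives at least $\lfloor k/2^i\rfloor$ of the first $k$ calls. Theorem~\ref{thm:linear}, applied at a global minimizer, covers at least one of the runs.
\end{proof}

The constants in the corollary absorb an exhaustive search for a good box, as they must for a global statement. The substance lies in the local rate.

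\begin{rem}[Inexact data]
The method does not depend on exact arithmetic. Suppose that each $v_k$ is only within $\sigma\le1$ of a subgradient, and that Step~1 is solved approximately, with $\ip{w_k}{U_k(x_k)}\le\sigma$ and with $x_k$ still on the corresponding face whenever a face normal is used. The ball in the proof of Theorem~\ref{thm:linear}, with half the radius, survives as long as $t^a$ exceeds a fixed multiple of $\sigma$. The same linear rate thus holds down to accuracy $O(\sigma^{1/a})$. Function values are used only to select $\hat x_k$.
\end{rem}

\section{Optimality conditions without a gap}\label{sec:opt}

Drusvyatskiy and Ioffe \cite[Section 5]{DI} asked whether \eqref{eq:qg} can be recognized from the subdifferential, without assuming that $\xb$ is a minimizer. Their necessary conditions and their sufficient conditions do not coincide. Characterizations have since been given through tangency varieties \cite{Pham} and, for certain classes of functions, through graphical derivatives \cite{CHNT}.

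Theorem~\ref{thm:main} yields one of a different type. For convex $f$, growth is certified by the inequality $\ip{v}{x-\xb}\ge\alpha\|x-\xb\|^2$. The following is its semi-algebraic counterpart.

\begin{thm}[Polynomial certificates of growth]\label{thm:opt}
Consider a locally Lipschitz semi-algebraic function $f\colon\R^n\to\R$, a point $\xb$, and a number $\alpha\ge0$. The following are equivalent.
\begin{enumerate}
\item We have $f(x)>f(\xb)+\frac\alpha2\|x-\xb\|^2$ for all $x\ne\xb$ near $\xb$.
\item There is a polynomial mapping $V\colon\R^n\to\R^n$ such that, for all $x\ne\xb$ near $\xb$ and all $v\in\partial f(x)$,
\[
\ip{x-\xb}{V(x)}>0\qquad\text{and}\qquad\ip{v}{V(x)}>\alpha\ip{x-\xb}{V(x)} .
\]
\end{enumerate}
In particular, $\xb$ is a strict local minimizer exactly when 2 holds with $\alpha=0$, and $f$ grows quadratically at $\xb$ exactly when 2 holds for some $\alpha>0$.
\end{thm}

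\begin{proof}
Assume $\xb=0$ and $f(0)=0$. Put $h_1=f-\frac\alpha2\|\cdot\|^2$ and $h_2=\frac12\|\cdot\|^2$, so that $\partial h_1(x)=\partial f(x)-\alpha x$.

\smallskip\noindent\underline{$1\Rightarrow2$:}
By Theorem~\ref{thm:loj}, there are $c>0$ and an integer $\nu\geq1$ such that $h_1(x)$ and $h_2(x)$ are both at least $c\|x\|^{2\nu}$ near the origin. Apply Theorem~\ref{thm:main} to $\{h_1,h_2\}$ and substitute $t=c\|x\|^{2\nu}$.

\smallskip\noindent\underline{$2\Rightarrow1$:}
The first inequality forces $V(0)=0$. It also shows that the solution of $\dot x=-V(x)$ from any $x_0\ne0$ near the origin has decreasing norm and converges to the origin, without reaching it in finite time. By \eqref{eq:clarke} and the second inequality, $h_1$ has negative derivative almost everywhere along this solution. Hence $h_1(x_0)>h_1(0)=0$.
\end{proof}

The implication $2\Rightarrow1$ did not use semi-algebraicity.

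\section{Beyond semi-algebraic functions}\label{sec:omin}

The proof of Theorem~\ref{thm:main} is algebraic, and it does not cover functions built from exponentials or logarithms. For these we obtain a slower rate, still polylogarithmic, from a much simpler method. Nested bisection is classical for convex problems. We show that locally it needs no convexity.

\begin{alg}[Nested bisection]\label{alg:bis}
The input is a box $Q=\prod_j[a_j,b_j]$ and an integer $k\ge0$. We define vectors $g(s_1,\dots,s_j)\in\R^n$ recursively. For $j=n$, this is the subgradient returned by the oracle at $(s_1,\dots,s_n)$. For $1\le j\le n$, the vector $g(s_1,\dots,s_{j-1})$ is computed as follows, where $g[s]$ abbreviates $g(s_1,\dots,s_{j-1},s)$.
\begin{enumerate}
\item If $g[a_j]_j\ge0$, return $g[a_j]$. Otherwise, if $g[b_j]_j\le0$, return $g[b_j]$.
\item If neither holds, bisect $[a_j,b_j]$ a total of $k$ times, always keeping an interval $[l,u]$ with $g[l]_j<0\le g[u]_j$. Return the convex combination of $g[l]$ and $g[u]$ whose $j$-th coordinate is zero.
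\end{enumerate}
The method evaluates $g$ at the empty list, using at most $(k+2)^n$ oracle calls. It outputs the queried point $\hat x$ of least value.
\end{alg}

The two ends of a final interval may lead to entirely different local minimizers in the remaining variables. The next lemma shows that this does no harm.

To state it, consider words $\omega$ of length at most $n$ over $\{0,1\}$. Write $\nu\succeq\omega$ if $\nu$ has length $n$ and begins with $\omega$. A \emph{tree} consists of the following data:
\begin{itemize}
\item a real number $s_\omega$ for each nonempty word $\omega$, which determines for each word $\nu$ of length $n$ the point $x_\nu=(s_{\nu_1},s_{\nu_1\nu_2},\dots,s_\nu)$;
\item subgradients $v_\nu\in\partial f(x_\nu)$, and weights $p_\nu\ge0$ summing to one.
\end{itemize}
For a word $\omega$ of length $j-1<n$, set
\[
\Delta_\omega=s_{\omega1}-s_{\omega0},\qquad G_\omega=\sum_{\nu\succeq\omega}p_\nu(v_\nu)_j .
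\]
The tree is \emph{balanced at $\xb$} if $\Delta_\omega\ge0$ and $G_\omega\cdot(s_{\omega0}-\xb_j)\le0$ for all such $\omega$.

\begin{lem}[Balanced trees]\label{lem:tree}
Consider a locally Lipschitz definable function $f\colon\R^n\to\R$, with Lipschitz constant $L>0$ near a point $\xb$. There is $r>0$ such that every tree that is balanced at $\xb$ and has all its points in $\B_r(\xb)$ satisfies
\[
\min_\nu f(x_\nu)\le f(\xb)+nL\max_\omega\Delta_\omega .
\]
\end{lem}

\begin{proof}
Assume $\xb=0$ and $f(\xb)=0$, and suppose that no such $r$ exists. By definable choice, there is a definable family of balanced trees, indexed by $\tau>0$, with $\|x_\nu(\tau)\|\le\tau$ and
\[
F_\nu(\tau):=f(x_\nu(\tau))>nL\,\Delta_\omega(\tau)\qquad\text{for all }\nu\text{ and }\omega .
\]
For small $\tau$, all the data are $C^1$ in $\tau$, and each curve $x_\nu$ stays in one manifold of Theorem~\ref{thm:proj}. Hence $F_\nu'=\ip{v_\nu}{x_\nu'}$.

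By the monotonicity theorem, a definable function that tends to zero as $\tau\searrow0$ has, for small $\tau$, a derivative of the same sign as the function itself. Apply this to $s_{\omega0}$, to $\Delta_\omega$, and to $F_\nu-nL\Delta_\omega$. For small $\tau$ we obtain
\[
G_\omega\,s_{\omega0}'\le0\qquad\text{and}\qquad 0\le nL\,\Delta_\omega'<F_\nu'\qquad\text{for all }\nu\text{ and }\omega .
\]
Grouping terms by coordinates, and writing $|\omega|$ for the length of $\omega$, we deduce
\begin{align*}
\min_\nu F_\nu'\le\sum_\nu p_\nu\ip{v_\nu}{x_\nu'}
&=\sum_{j=1}^n\ \sum_{|\omega|=j-1}\Big(G_\omega\,s_{\omega0}'+\Delta_\omega'\sum_{\nu\succeq\omega1}p_\nu(v_\nu)_j\Big)\\
&\le nL\max_\omega\Delta_\omega'<\min_\nu F_\nu' .
\end{align*}
This is a contradiction.
\end{proof}

\begin{thm}[Polylogarithmic complexity for definable functions]\label{thm:omin}
Consider a locally Lipschitz function $f\colon\R^n\to\R$ that is definable in an o-minimal structure, with Lipschitz constant $L>0$ near a point $\xb$. There is $r>0$ such that, for every box $Q$ with $\xb\in Q\subset\B_r(\xb)$ and every $k\ge0$, Algorithm~\ref{alg:bis} satisfies
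\[
f(\hat x)\le f(\xb)+nL\,2^{-k}\max_j(b_j-a_j).
\]
Thus accuracy $\varepsilon$ costs $O(\log^n(1/\varepsilon))$ oracle calls.
\end{thm}

\begin{proof}
Unroll the recursion to form a tree. Consider the call attached to a word $\omega$ of length $j-1$. If it ends in Step~2, set $s_{\omega0}=l$ and $s_{\omega1}=u$, with the two convex weights used there. If it ends in Step~1, let both numbers equal the chosen endpoint, with weights $\frac12$, and duplicate the subtree. Let $p_\nu$ be the product of the weights along $\nu$.

Then $G_\omega$ is a nonnegative multiple of the $j$-th coordinate of the vector returned by that call. After Step~2 it is zero. After Step~1, either $G_\omega\ge0$ and $s_{\omega0}=a_j\le\xb_j$, or $G_\omega\le0$ and $s_{\omega0}=b_j\ge\xb_j$. The tree is therefore balanced at $\xb$. All its points were queried, and $\Delta_\omega\le2^{-k}(b_j-a_j)$. Lemma~\ref{lem:tree} completes the proof.
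\end{proof}

We do not know whether the exponent $n$ can be replaced by an absolute constant in every o-minimal structure.

\end{document}
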